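# Exact solution of Lam's weighted random walk in every affine Weyl group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lam's reduced random walk moves through the alcoves of an affine Weyl group without crossing any hyperplane twice. We solve this walk, weighted by Kac or dual Kac labels, uniformly in all types. The coordinates of its limiting direction are the ratios (Dynkin index)/(dimension) of the fundamental Kirillov–Reshetikhin modules. Its chamber probabilities count paths in the quantum Bruhat graph. Its cumulants and large deviations are determined by second moments of Macdonald polynomials. The method also covers the deformation in which hyperplanes may be recrossed. In type A it gives the covariance matrix and the joint cumulant generating function of the currents of the multispecies ASEP on a ring.

## 1. Introduction

### 1.1 The walk

Let $R$ be an irreducible reduced root system of rank $r$ in a Euclidean space $V$. Write $\alpha_1,\dots,\alpha_r$ for the simple roots, $\omega_i$ for the fundamental weights, $\rho=\sum\omega_i$, $C$ for the open dominant chamber, and $W$ for the Weyl group, with longest element $w_0$.

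Let $\vartheta$ be either the highest root or the highest short root, and normalize $|\vartheta|^2=2$. Put $\alpha_0=-\vartheta$ and define positive integers $c_i$ by
$$c_0=1,\qquad \sum_{i=0}^r c_i\alpha_i^\vee=0. \tag{1}$$
Let $a_i(u)=(\alpha_i,u)+\delta_{i0}$, and let $s_i$ be the reflection in the hyperplane $a_i=0$, with linear part $\bar s_i$. The $s_i$ generate an affine Weyl group $\widetilde W$ with fundamental alcove $A=\{u:\text{all }a_i(u)>0\}$. There are two cases.

* If $\vartheta$ is the highest root, $\widetilde W$ is the affine Weyl group of $R$ and the $c_i$ are its **dual Kac labels**. For a root $\beta$ put $\beta^*=\beta^\vee$.
* If $\vartheta$ is the highest short root, $\widetilde W$ is the affine Weyl group of $R^\vee$ and the $c_i$ are its **Kac labels**. Put $\beta^*=\beta$.

The $\beta^*$ form a root system and span the translation lattice $Q^*$ of $\widetilde W$. Let $h(\beta)$ be the height of $\beta^*$.

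Fix $0\le t<1$. The walk $X_\tau\in\widetilde W$ starts at the identity and has a Poisson clock of rate $c_i$ for each $i$. When clock $i$ rings, $x$ moves to $xs_i$ with probability $1$ if $\ell(xs_i)>\ell(x)$, and with probability $t$ otherwise. For $t=0$, the alcoves $X_\tau A$ perform Lam's weighted reduced walk [L, Remark 5] in continuous time. Let $\xi_\tau$ be the dominant element of the orbit $WX_\tau(0)$.

If $x(u)=w^{-1}u+\eta$, call $w\in W$ the *type* of $x$ and $\eta$ its *position*. The step $x\to xs_i$ changes the type to $\bar s_iw$ and adds $\delta_{i0}w^{-1}\vartheta$ to the position. Call the step *forward* if $w^{-1}\alpha_i<0$.

The *periodic walk* $Z_\tau$ has the same clocks. It accepts forward steps with probability $1$ and other steps with probability $t$. Its type is a Markov chain on $W$, irreducible by [L, Proposition 1]. Let $\zeta$ be its stationary law. Let $J_\tau$ be the position of $Z_\tau$, and put
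$$\Lambda(\gamma)=\lim_{\tau\to\infty}\frac1\tau\log\mathbb E\,e^{(\gamma,J_\tau)},\qquad \psi=\nabla\Lambda(0),\qquad \Sigma=\nabla^2\Lambda(0).$$

Folding $X$ into $C$ by the action of $W$ gives the periodic walk with steps out of $C$ suppressed. Such steps are never forward. So for $t=0$ the processes $\xi$ and $J$ have the same law.

### 1.2 Previous results

For $t=0$, Lam [L] proved that the walk has a limiting direction up to $W$. He expressed this direction and the chamber probabilities through $\zeta$, and asked for a description of $\zeta$ for every $W$. For the weighted walk he suggested that $\zeta(w)/\zeta(w_0)$ is an integer and that the direction is close to that of $\rho$ [L, Remarks 1 and 5].

**Direction.** Ayyer and Linusson [AL] found it in type A. Aas, Ayyer, Linusson and Potka [AALP] found it case by case for $\tilde B_n$ and $\tilde D_n$ with Kac labels and for $\tilde C_n$ with dual Kac labels. They asked for an explanation of a numerical coincidence between $\tilde C_n$ and $\tilde D_{n+1}$.

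**Stationary law.** In type A it is due to Ferrari and Martin [FM] for $t=0$, and to [PEM, Mar] for $t>0$. It was related to Macdonald polynomials in [CGW], and the type C chain was related to Koornwinder polynomials in [CGGW]. Mandelshtam and Valencia-Porras [MV] recently gave a combinatorial formula for $\tilde C_n$ with dual Kac labels and $t=0$.

**Fluctuations.** For one species on a ring, the variance and higher cumulants of the current are known [DM, DL, P]. Cantini [Ca] studied two species by nested Bethe ansatz. For the open ASEP, Finn and Vanicat [FV] conjectured that the cumulant generating function arises as a limit of Koornwinder polynomials.

I know of no earlier type-uniform solution of any of these three problems.

### 1.3 Results

For a dominant weight $\lambda$, let $P_\lambda=\sum_\nu m_{\lambda\nu}(q,t)e^\nu$ be the equal-parameter Macdonald polynomial for the affine root system with simple roots $a_0,\dots,a_r$. Define
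$$\sigma_\lambda(q)=\frac{1-t}{r}\cdot\frac{\sum_\nu m_{\lambda\nu}(q,t)\,|\nu|^2}{\sum_\nu m_{\lambda\nu}(q,t)}.$$
Let $W_i$ be the $i$-th fundamental Kirillov–Reshetikhin module of this affine type. Its Dynkin index is $I(W_i)=r^{-1}\sum|\nu|^2$, summed over its weights with multiplicity.

**Theorem 1 (direction).** *Almost surely $\xi_\tau/\tau\to\psi$, and $(\xi_\tau-\tau\psi)/\sqrt\tau$ converges in law to $N(0,\Sigma)$. The vector $\psi$ lies in $C$ and equals $\sum_{i=1}^r\sigma_{\omega_i}(1)\,\alpha_i^\vee$. In particular, for Lam's walk ($t=0$),*
$$\boxed{\ \psi=\sum_{i=1}^r\frac{I(W_i)}{\dim W_i}\,\alpha_i^\vee\ }$$

Section 5.3 lists these numbers in all types.

To describe $\zeta$, consider the auxiliary arrangement of hyperplanes $(u,\beta^\vee)=k$, with $\beta>0$ and $k\in\mathbb Z$. Let $A'$ be its alcove in $C$ with vertex $0$. For a weight $\lambda\in C$, a *wall sequence* is the list $(\beta_1,k_1),\dots,(\beta_l,k_l)$ of hyperplanes crossed by a minimal gallery from $A'$ to $\lambda-A'$. It enumerates the pairs with $0<k<(\lambda,\beta^\vee)$.

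Let $B_\beta(y)$ be the $W\times W$ matrix with unit diagonal whose only other nonzero entries are
$$B_\beta(y)_{w,\,ws_\beta}=t^{(\ell(w)-\ell(ws_\beta)-1)/2}\,\frac{1-t}{1-yt^{h(\beta)}}\times\begin{cases}1,&w\beta<0,\\ y\,t^{h(\beta)},&w\beta>0.\end{cases}$$
The total exponent of $t$ is a nonnegative integer, because $\ell(s_\beta)\le 2h(\beta)-1$.

**Theorem 2 (stationary law and chambers).** *Take a wall sequence for $\rho$. Then $\zeta$ is proportional to the vector*
$$N=B_{\beta_1}(1)\cdots B_{\beta_l}(1)\,\mathbf 1 .$$
*The walk $X$ eventually stays in the chamber $wC$ with probability $\zeta(ww_0)$.*

*For $t=0$, $N(w)$ counts the subsets $\{j_1<j_2<\cdots\}$ of $\{1,\dots,l\}$ with the following property. In the sequence $w,\ ws_{\beta_{j_1}},\ ws_{\beta_{j_1}}s_{\beta_{j_2}},\dots$, each multiplication by $s_\beta$ lowers the length by $1$ or raises it by $2h(\beta)-1$. In this case $\zeta(w)/\zeta(w_0)=N(w)$ is an integer, and $\zeta(w_0)=1/\prod_i\dim W_i$.*

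**Theorem 3 (fluctuations).**

(a) *Expand $\epsilon\,\sigma_\lambda(e^{-\epsilon})=\sum_{m\ge1}p_m(\lambda)\epsilon^m$. Then $p_m$ is a polynomial in $\lambda$ of degree at most $m$, and its part of degree $m$ is $\partial_\lambda^m\Lambda(0)/m!$. Hence every joint cumulant rate is given by a finite formula:*
$$\partial_{\lambda_1}\cdots\partial_{\lambda_m}\Lambda(0)=\sum_{I\subseteq\{1,\dots,m\}}(-1)^{m-|I|}\,p_m\Big(\sum_{i\in I}\lambda_i\Big).$$

(b) *If $\epsilon\downarrow0$ and $\lambda$ varies so that $\epsilon\lambda\to\gamma\in C$, then*
$$\epsilon\,\sigma_\lambda(e^{-\epsilon})\longrightarrow\Lambda(\gamma).$$

Since $\Lambda$ is real analytic, either part determines it on all of $V$. Its Legendre transform is the large deviation rate function of $J_\tau/\tau$, and thus of $\xi_\tau/\tau$ when $t=0$. Part (b) is an analogue, for these root systems, of the relation conjectured in [FV].

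For $R=A_{n-1}$, the chain on $W$ is the ASEP with $n$ species on a ring of $n$ sites, with rates $1$ and $t$. Every multispecies ASEP on this ring is obtained from it by merging species. Here $V=\{\gamma\in\mathbb R^n:\sum\gamma_j=0\}$, and $(J_\tau,\omega_k)$ is the integrated current through one bond of the $k$ species of highest priority.

**Theorem 4 (multispecies ASEP).** *Let $R=A_{n-1}$.*

(a) *For $k\ge l$ and $d=k-l$,*
$$\Sigma(\omega_k,\omega_l)=\frac{2(1-t)}{n(n-1)}\sum_{j\ge1}\frac{j(j+d)(1-t^{2j+d})}{(1-t^j)(1-t^{j+d})}\cdot\frac{\binom n{k+j}\binom n{l-j}}{\binom nk\binom nl}.$$

(b) *For a polynomial $\phi$ of degree less than $n$, let $K_\phi$ be the matrix of multiplication by $\phi$ on $\mathbb R[x]/(x-1)^n$ in the basis $1,x,\dots,x^{n-1}$. For $I\subseteq\{1,\dots,n\}$ put $\|I\|=\sum_{i\in I}i-\binom{|I|+1}2$. For $\gamma\in V$ near $0$ there is a unique $\phi$ near $1$ with*
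$$\sum_{|I|=k}t^{\|I\|}\det(K_\phi)_{I,I}=\sum_{|I|=k}t^{\|I\|}\prod_{i\in I}e^{\gamma_i}\qquad(1\le k\le n),\tag{2}$$
*and then $\Lambda(\gamma)=-(1-t)\phi'(1)$.*

The case $k=l$ of (a) is the Derrida–Mallick formula [DM]. For $t=0$, equation (2) says that the leading principal minors of $K_\phi$ are $e^{\gamma_1+\dots+\gamma_k}$.

The proofs depend on relation (1). We make no claim about other rates. In particular, the walk with equal rates is covered only in types $\tilde A$ and $\tilde C$.

## 2. The exchange equation

### 2.1 The tilted generator

For $\gamma\in V$, define operators $M_i=M_i(\gamma)$ on $U=\mathbb C^W$ by
$$(M_ig)(w)=\begin{cases}z_i(w)\,g(\bar s_iw),&w^{-1}\alpha_i<0,\\ t\,z_i(w)\,g(\bar s_iw)+(1-t)g(w),&w^{-1}\alpha_i>0.\end{cases}$$
Here $z_0(w)=e^{(\gamma,w^{-1}\vartheta)}$, and $z_i=1$ for $i\neq0$. Put
$$L_\gamma=\sum_ic_i(M_i-1).$$
This is the generator of $Z$ acting on functions of the form $e^{(\gamma,\eta)}g(w)$.

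By Perron–Frobenius theory, $\Lambda(\gamma)$ is the top eigenvalue of $L_\gamma$. It is simple, and is analytic and convex in $\gamma$. The central limit theorem and the large deviation principle for $J$ follow in the usual way.

Let $\mathcal H$ be the Hecke algebra of $\widetilde W$, with $(T_i-1)(T_i+t)=0$. Then $T_xT_i$ equals $T_{xs_i}$ if the length increases, and $tT_{xs_i}+(1-t)T_x$ otherwise. This is the transition rule of $X$. Far inside $C$ the rules for $X$ and $Z$ agree. Therefore $T_i\mapsto M_i(\gamma)$ defines a representation of $\mathcal H$.

### 2.2 Facts about Macdonald polynomials

Regard $e^\mu$ as the function $u\mapsto q^{(\mu,u)}$ on $V$. The algebra $\mathcal H$ acts on the span of these functions by
$$(T_iF)(u)=F(u)+\frac{1-tq^{a_i(u)}}{1-q^{a_i(u)}}\big(F(s_iu)-F(u)\big).\tag{3}$$
Put $S_i=T_i-1+t$, so that $S_iT_i=t$, and define $S_x$ by reduced words. For dominant $\eta\in Q^*$, let $Y^\eta=S_x$, where $x$ is translation by $\eta$. Our $S_i$ is $t^{1/2}$ times the generator used in [M2, RY, OS].

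Let $E_\lambda$ be the monic nonsymmetric Macdonald polynomial of a dominant weight $\lambda$. Let $W^\lambda$ be the set of minimal representatives of $W/\mathrm{Stab}(\lambda)$. We use three known facts.

**(M1)** [M2, Chapter 5; OS, §2]. If $i\ge1$ and $s_i\lambda=\lambda$, then $S_iE_\lambda=tE_\lambda$. Moreover
$$Y^\eta E_\lambda=q^{-(\lambda,\eta)}t^{n(\lambda,\eta)}E_\lambda,\qquad P_\lambda=\sum_{w\in W^\lambda}S_wE_\lambda .$$
Here $n(\lambda,\eta)$ counts the hyperplanes separating $A$ from $A+\eta$ whose normals are orthogonal to $\lambda$.

**(M2)** [RY, OS]. The coefficients of $E_\lambda$ are polynomials in $q,t$ divided by products of factors $1-q^at^b$ with $a,b\ge1$. For $0<q\le1$ and $0\le t<1$, all $m_{\lambda\nu}$ are nonnegative, and $m_{\lambda\lambda}=1$.

**(M3)** (The Ram–Yip formula [RY], in the generality of [OS].) Let $\lambda\in C$ and take a wall sequence for $\lambda$. Then, as column vectors,
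$$(S_wE_\lambda)_{w\in W}=\tilde B_1\cdots\tilde B_l\,(e^{w\lambda})_{w\in W}.$$
The matrix $\tilde B_j$ is $B_{\beta_j}(y_j)$ with its $(w,ws_{\beta_j})$ entry multiplied by $e^{k_jw\beta_j}$, where
$$y_j=q^{d_j((\lambda,\beta_j^\vee)-k_j)},\qquad \beta_j^*=d_j\beta_j^\vee.$$
Expanding the product gives the usual sum over folded alcove walks starting at $w$. An off-diagonal entry of $\tilde B_j$ is a fold at step $j$.

### 2.3 A polynomial solution

Put $q=e^{-\epsilon}$ and $\gamma=\epsilon\lambda$. Let $U_\lambda\subseteq U$ consist of the functions that depend only on $w\lambda$. It has a basis of indicator functions $\delta_\mu$, $\mu\in W\lambda$.

The next lemma is a form of the known correspondence between Macdonald polynomials and solutions of the quantum Knizhnik–Zamolodchikov equations [KT, St]. We prove it in our conventions.

**Lemma 5.** *The space $U_\lambda$ is invariant under the $M_i(\epsilon\lambda)$. There is an $\mathcal H$-module map $\Psi$ from $U_\lambda$ to the representation (3) with $\Psi(\delta_{w\lambda})=S_wE_\lambda$ for $w\in W^\lambda$. In particular $\Psi(\mathbf 1)=P_\lambda$.*

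*Proof.* If $(w\lambda,\alpha_i)\ne0$, its sign decides whether step $i$ is forward, and $z_i(w)$ depends only on $w\lambda$. If it is zero, then $(M_ig)(w)=g(w)$ for all $g\in U_\lambda$. This proves invariance. It also gives two formulas:

* $S_i\delta_\mu=t\delta_\mu$ if $(\mu,\alpha_i)=0$.
* $S_i\delta_\mu=z\,\delta_{\bar s_i\mu}$ if $(\mu,\alpha_i)>0$, where $z$ is the factor $z_i$ of the forward step from $\bar s_i\mu$ to $\mu$.

Thus $S_w\delta_\lambda=\delta_{w\lambda}$ for $w\in W^\lambda$. For dominant $\eta$, a minimal gallery from $A$ to $A+\eta$ has only forward steps. Applying the two formulas along it gives
$$Y^\eta\delta_\lambda=e^{(\gamma,\eta)}t^{n(\lambda,\eta)}\delta_\lambda .$$
So $\delta_\lambda$ satisfies the eigenvector relations listed for $E_\lambda$ in (M1).

Let $t>0$. By Bernstein's basis theorem, $\mathcal H$ is spanned by the elements $S_wY^\eta(Y^{\eta'})^{-1}$ with $w\in W$. Hence the universal cyclic module with these relations has dimension at most $|W^\lambda|$. It surjects onto $U_\lambda$, so it equals $U_\lambda$. Therefore $\delta_\lambda\mapsto E_\lambda$ extends to a module map. By (M2), the resulting identities persist at $t=0$ and at $q=1$. ∎

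Let $\Phi(u)$ be the linear functional $g\mapsto\Psi(g)(u)$ on $U_\lambda$, written as a row vector. By (3), Lemma 5 says that
$$\Phi(s_iu)=\Phi(u)\Big[1+b\big(\epsilon a_i(u)\big)(M_i-1)\Big],\tag{4}$$
where
$$b(a)=\frac{1-e^{-a}}{1-te^{-a}}=\frac a{1-t}+O(a^2).$$

## 3. The stationary law

We prove Theorem 2, apart from the chamber probabilities, which are treated in §5.2.

Set $q=1$, and let $\mathrm{ev}(F)$ be the sum of the coefficients of $F$. By (3),
$$(T_i-1)e^\mu=(1-te^{\alpha_i})\,\frac{e^{-(\mu,\alpha_i^\vee)\alpha_i}-1}{1-e^{\alpha_i}}\,e^\mu .$$
Hence $\mathrm{ev}((T_i-1)e^\mu)=(1-t)(\mu,\alpha_i^\vee)$. Relation (1) now gives
$$\mathrm{ev}\circ\sum_ic_i(T_i-1)=0 .$$
Take $\lambda=\rho$, so that $U_\lambda=U$. Lemma 5 gives $\mathrm{ev}\circ\Psi\circ L_0=0$. Thus $w\mapsto\mathrm{ev}(S_wE_\rho)$ is a stationary measure. By (M3) it equals $N$, whose entries are at least $1$.

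At $t=0$, an off-diagonal entry of $B_\beta(1)$ is $1$ if its exponent of $t$ vanishes, and is $0$ otherwise. This gives the stated count.

A wall sequence for $\rho$ contains no simple root. So $\ell(w_0s_{\beta_j})\le\ell(w_0)-3$ for every $j$, and $N(w_0)=1$.

Finally, at $q=1$ and $t=0$ it is known that
$$P_\lambda=\prod_i(\operatorname{ch}W_i)^{(\lambda,\alpha_i^\vee)}.\tag{5}$$
See [LNSSS] for the untwisted types and [CI, FK, H] for the twisted types. Hence $\sum_wN(w)=\mathrm{ev}(P_\rho)=\prod_i\dim W_i$. ∎

## 4. Proof of Theorem 3

### 4.1 The generator inside the difference equation

The next lemma is where the Kac labels enter. Put $\kappa=1/(1-t)$.

**Lemma 6.** *There is an operator $G(s,\epsilon,\gamma)$, independent of $\lambda$, which is a polynomial in the $M_i(\gamma)$ with coefficients analytic near $(s,\epsilon)=(0,0)$, such that*
$$\Phi((n+1)\vartheta)=\Phi(n\vartheta)\,G(n\epsilon,\epsilon,\epsilon\lambda),\qquad G=1+2\kappa sL_\gamma+O(|\epsilon|+s^2).$$

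*Proof.* Write translation by $\vartheta$ as $s_{i_l}\cdots s_{i_1}$, and put $g_k(u)=a_{i_k}(s_{i_{k-1}}\cdots s_{i_1}u)$. Iterating (4) gives
$$\Phi(u+\vartheta)=\Phi(u)\prod_{k=1}^l\Big[1+b\big(\epsilon g_k(u)\big)(M_{i_k}-1)\Big].$$
At $u=n\vartheta$, each $\epsilon g_k(u)$ is a linear form in $s=n\epsilon$ and $\epsilon$. This defines $G$. Its expansion follows once we show that
$$\sum_{k:\,i_k=i}g_k(u)=c_i(\vartheta,u)+\text{const}.\tag{6}$$

Let $o_i$ be the vertex of $A$ opposite the wall $a_i=0$. By (1), the function $\sum_j2c_ja_j/|\alpha_j|^2$ is identically $1$. Evaluating at $o_i$ gives $2c_ia_i(o_i)=|\alpha_i|^2$.

Put $f_i(u)=\frac{c_i}2|u-o_i|^2$. For $j\ne i$, the reflection $s_j$ fixes $o_i$ and so preserves $f_i$. Also
$$f_i(s_iu)-f_i(u)=\frac{2c_i\,a_i(o_i)\,a_i(u)}{|\alpha_i|^2}=a_i(u).$$
The sum in (6) therefore telescopes to $f_i(u+\vartheta)-f_i(u)=c_i(\vartheta,u)+\text{const}$. ∎

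Consequently
$$\Phi(n\vartheta)=\Phi(0)\,D_n(\epsilon,\epsilon\lambda),\qquad D_n(\epsilon,\gamma)=\prod_{j=0}^{n-1}G(j\epsilon,\epsilon,\gamma).\tag{7}$$

Write $\langle\cdot\rangle$ for the average over $\nu$ with weights $m_{\lambda\nu}$. These weights are $W$-invariant, and $W$ acts irreducibly on $V$. Hence
$$\langle(\nu,\vartheta)^2\rangle=\tfrac2r\langle|\nu|^2\rangle=2\kappa\,\sigma_\lambda(q).\tag{8}$$

### 4.2 Proof of part (a)

First treat $\gamma$ as an independent variable and expand in $\epsilon$:
$$G(n\epsilon,\epsilon,\gamma)=\sum_jG^{(j)}(n)\epsilon^j,\qquad D_n=\sum_mD^{(m)}(n)\epsilon^m.$$
Each $G^{(j)}$ is a polynomial in $n$ of degree at most $j$. We have $G^{(0)}=1$ and $G^{(1)}=2\kappa nL_\gamma+\text{const}$, and
$$D^{(m)}(n+1)-D^{(m)}(n)=\sum_{j\ge1}D^{(m-j)}(n)\,G^{(j)}(n).$$
By induction, $D^{(m)}$ is a polynomial in $n$ of degree at most $2m$, and its coefficient of $n^{2m}$ is $(\kappa L_\gamma)^m/m!$. So the coefficient of $n^{2k}$ in $D_n$ is a formal power series of the form
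$$\frac{(\kappa\epsilon)^k}{k!}H_k(\epsilon,\gamma),\qquad H_k(0,\gamma)=L_\gamma^k.$$

Now fix $\lambda$ and put $\gamma=\epsilon\lambda$. By (M2), $\Phi(n\vartheta)$ is a finite sum $\sum_\nu\Phi_\nu e^{-\epsilon n(\nu,\vartheta)}$ in which each $\Phi_\nu$ is a power series in $\epsilon$. Its coefficient of $n^{2k}$ is
$$\frac{\epsilon^{2k}}{(2k)!}\sum_\nu(\nu,\vartheta)^{2k}\Phi_\nu .$$
Let $\hat\Phi=\Phi(0)/P_\lambda(0)$. By (M2) this is a power series in $\epsilon$, and $\hat\Phi\mathbf 1=1$. At each order in $\epsilon$, (7) is an identity of polynomials in $n$. Comparing the coefficients of $n^{2k}$, and using (8) when $k=1$, gives
$$\hat\Phi\,H_k(\epsilon,\epsilon\lambda)=O(\epsilon^k),\qquad \hat\Phi\,H_1(\epsilon,\epsilon\lambda)\mathbf 1=\epsilon\,\sigma_\lambda(e^{-\epsilon}).\tag{9}$$

Let $\Pi=\mathbf 1\zeta$ be the spectral projection of $L_0$ onto the constants. Since $0$ is a simple eigenvalue of $L_0$, the operator $L_0^k+\Pi$ is invertible. Hence $H_k+\Pi$ is invertible as a power series in $(\epsilon,\gamma)$. Define
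$$F_k(\epsilon,\gamma)=\zeta\,(H_k+\Pi)^{-1}H_1\mathbf 1 .$$
This series does not depend on $\lambda$.

After substituting $\gamma=\epsilon\lambda$, all these operators preserve $U_\lambda$. On $U_\lambda$, the first equation in (9) gives $\hat\Phi(H_k+\Pi)=\zeta+O(\epsilon^k)$. The second then gives
$$\epsilon\,\sigma_\lambda(e^{-\epsilon})=F_k(\epsilon,\epsilon\lambda)+O(\epsilon^k).\tag{10}$$

Let $\zeta_\gamma$ be the left Perron vector of $L_\gamma$, normalized by $\zeta_\gamma\mathbf 1=1$. Since $\Lambda(0)=0$, we have $\zeta_\gamma(L_\gamma^k+\Pi)=\zeta+O(|\gamma|^k)$. Therefore
$$F_k(0,\gamma)=\zeta_\gamma L_\gamma\mathbf 1+O(|\gamma|^k)=\Lambda(\gamma)+O(|\gamma|^k).\tag{11}$$

Take $k>m$. By (10), $p_m(\lambda)$ is the homogeneous part of degree $m$ of $F_k$, evaluated at $(1,\lambda)$. By (11), its part of degree $m$ in $\lambda$ is $\partial_\lambda^m\Lambda(0)/m!$. The cumulant formula follows by polarization. ∎

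Since $P_0=1$, we have $p_1(0)=0$. The case $m=1$ therefore reads
$$(\psi,\lambda)=\sigma_\lambda(1).\tag{12}$$
With (5), this gives both formulas for $\psi$ in Theorem 1.

### 4.3 Proof of part (b)

Let $\epsilon\downarrow0$ with $\epsilon\lambda\to\gamma\in C$. Eventually $\lambda\in C$, so $U_\lambda=U$.

**Step 1.** *There is a positive probability vector $v$ such that $\Phi(u)/P_\lambda(u)\to v$ whenever $u\in V$ varies with $\epsilon u\to0$.*

Fix a minimal gallery from $A'$ to $A'+\rho$. Let $B$ be the ordered product of the matrices $B_\beta(e^{-(\gamma,\beta^*)})$ along it. Every simple root occurs in this gallery. So $B$ is nonnegative, has positive diagonal, and has $B_{w,ws_i}>0$ for all $w$ and all $i\ge1$. This holds also when $t=0$. Thus $B$ is primitive. Let $v^{\mathsf T}$ be its normalized right Perron vector.

Fix an integer $m$. For small $\epsilon$ we can choose the gallery in (M3) to begin with $m$ successive translates of the fixed gallery. The concatenation is minimal, because all its crossings are in the positive direction.

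In these first $m$ blocks, the factors $e^{k_jw\beta_j}$ evaluated at $u$ tend to $1$, and $y_j\to e^{-(\gamma,\beta_j^*)}$. So the product of these blocks tends to $B^m$. The rest of the product in (M3) is a nonzero nonnegative vector.

Every limit point of $\Phi(u)^{\mathsf T}/P_\lambda(u)$ therefore lies in the cone $B^m\mathbb R_{\ge0}^W$, for every $m$. The intersection of these cones is the Perron ray. This proves Step 1.

**Step 2.** Fix $s\ge0$ and let $n=\lfloor s/\sqrt\epsilon\rfloor$. By Lemma 6, the $j$-th factor of $D_n$ is $\exp(2\kappa j\epsilon L_{\epsilon\lambda})+O(\epsilon)$. There are $O(\epsilon^{-1/2})$ factors, each of norm $1+O(\epsilon^{1/2})$. Hence $D_n\to\exp(\kappa s^2L_\gamma)$. By (7) and Step 1,
$$\Phi(n\vartheta)/P_\lambda(0)\longrightarrow v\exp(\kappa s^2L_\gamma).$$
Step 1 with $u=n\vartheta$ shows that this limit is proportional to $v$, for every $s$. So $v$ is a positive left eigenvector of $L_\gamma$, and its eigenvalue must be $\Lambda(\gamma)$. Pairing with $\mathbf 1$ gives
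$$\big\langle e^{-n\epsilon(\nu,\vartheta)}\big\rangle\longrightarrow e^{\kappa s^2\Lambda(\gamma)}.$$

The random variable $\sqrt\epsilon\,(\nu,\vartheta)$ is symmetric. Its moment generating function is thus even and is increasing on $[0,\infty)$, so it converges to $e^{\kappa s^2\Lambda(\gamma)}$ at every real $s$. It follows that the second moments converge:
$$\epsilon\langle(\nu,\vartheta)^2\rangle\to2\kappa\Lambda(\gamma).$$
By (8), this is the claim. ∎

## 5. Completion of Theorems 1 and 2

### 5.1 The drift lies in $C$

Fix $j\ge1$. For $t=0$, the walk $Z$ crosses hyperplanes with normal $\alpha_j$ only forwards, and it does so at a positive rate by irreducibility. So $(\psi,\alpha_j)>0$.

Now let $t>0$. These hyperplanes cut $V$ into strips, which we number increasingly in the direction $\alpha_j$. Let $k(x)$ be the number of the strip containing $xA$. For $x$ of type $w$, put
$$\mu(x)=t^{-k(x)}\big(\zeta(w)+\zeta(ws_j)\big).$$

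The measure $\mu$ is invariant for $Z$. Indeed, it satisfies detailed balance across facets with normal $\alpha_j$. Across any other facet, $k$ is unchanged, and the step is forward for $w$ exactly when it is forward for $ws_j$. So the remaining terms of the balance equation at $x$ are $t^{-k(x)}$ times the sum of the balance equations for $\zeta$ at $w$ and at $ws_j$.

The measure $\mu$ gives a positive left null vector of $L_{-s\alpha_j}$ for some $s>0$. Hence $\Lambda(-s\alpha_j)=0=\Lambda(0)$.

On the line $\mathbb R\alpha_j$, the function $\Lambda$ is convex and analytic. It is also unbounded there, since the chain has a cycle whose displacement pairs positively with $\alpha_j$. It is therefore strictly convex on this line, and $(\psi,\alpha_j)>0$.

### 5.2 Limit theorems and chambers

For $t=0$, the limit theorems for $\xi$ are those for $J$. Let $t>0$.

Fix $\eta\in Q^*\cap C$, and let $y$ be translation by $k\eta$. Let $X^y$ follow the rule of $X$ but start at $y$. It agrees with a periodic walk until it reaches a wall of $C$. The identities $\Lambda(-s\alpha_j)=0$ give positive exponential martingales for the periodic walk. By the maximal inequality, a wall is ever reached with probability $O(e^{-ck})$, for some $c>0$.

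The law of $X^y_\tau$ is given by the coefficients of $T_y\exp\big(\tau\sum c_i(T_i-1)\big)$. By associativity, $X_\tau^y$ can be sampled from $X_\tau$ by at most $\ell(y)$ left multiplications by generators. Each of these moves the dominant representative of the position by at most $|\vartheta|$. So for all $\tau$ and $k$ there is a coupling with
$$\mathbb P\big(|\xi_\tau-J_\tau|>c'k\big)=O(e^{-ck}),$$
where the constants do not depend on $\tau$.

Take $k=\lceil\tau^{1/4}\rceil$. The central limit theorem then passes from $J$ to $\xi$. The strong law passes as well, by the large deviation bound for $J$, Borel–Cantelli at integer times, and a Poisson bound between them. This proves Theorem 1.

Now let $0\le t<1$. Since $\psi\in C$, the folded walk is eventually far from the walls. So $X$ eventually stays in one chamber, and the type of the folded walk converges in law to $\zeta$.

We finish with Lam's inversion argument [L, §4]. The anti-automorphism $T_x\mapsto T_{x^{-1}}$ shows that $X_\tau$ and $X_\tau^{-1}$ have the same law. Suppose $x(u)=w(w_1^{-1}u+\eta)$ with $\eta\in C$, so that $xA\subset wC$. Then
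$$x^{-1}(u)=w_1w_0\big((ww_0)^{-1}u-w_0\eta\big),\qquad -w_0\eta\in C.$$
Thus the folded type of $x^{-1}$ is $ww_0$. Hence $\mathbb P(X_\tau A\subset wC)\to\zeta(ww_0)$, which completes Theorem 2. ∎

### 5.3 The directions explicitly

Let $t=0$, and first take dual Kac labels. The characters of the $W_i$ are known [N, H]. For an irreducible module of the Lie algebra $\mathfrak g$ of $R$,
$$I(V(\mu))=\frac{(\mu,\mu+2\rho)\dim V(\mu)}{\dim\mathfrak g}.$$
Substituting gives the following table, in Bourbaki's numbering. Exceptional entries are left unreduced, as index over dimension.

| $R$ | coefficient of $\alpha_k^\vee$ in $\psi$, for $k=1,\dots,r$ |
|---|---|
| $A_{n-1}$ | $\frac{k(n-k)}{n(n-1)}$ |
| $C_n$ | $\frac{k(2n+2-k)}{2n(2n+1)}$ |
| $B_n,D_n$, with $\mathfrak g=\mathfrak{so}_m$ | $2\sum_{j\ge0}\binom{m-2}{k-1-2j}\Big/\sum_{j\ge0}\binom m{k-2j}$, and $\frac14$ at spin nodes |
| $G_2$ | $\frac27,\ \frac8{15}$ |
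| $F_4$ | $\frac{18}{53},\ \frac{1080}{1703},\ \frac{132}{299},\ \frac6{26}$ |
| $E_6$ | $\frac6{27},\ \frac{24}{79},\ \frac{156}{378},\ \frac{2148}{3732},\ \frac{156}{378},\ \frac6{27}$ |
| $E_7$ | $\frac{36}{134},\ \frac{372}{968},\ \frac{5400}{10451},\ \frac{479952}{640871},\ \frac{21144}{36080},\ \frac{684}{1673},\ \frac{12}{56}$ |
| $E_8$ | $\frac{1560}{4124},\ \frac{103320}{185877},\ \frac{8412480}{11315621},\ \frac{29706692280}{26994988264},\ \frac{295111800}{328909133},\ \frac{2515980}{3658621},\ \frac{16320}{34752},\ \frac{60}{249}$ |

Kac labels reduce to this table by folding.

**Corollary 7.** *With Kac labels, the limiting directions for $\tilde B_n,\tilde C_n,\tilde F_4,\tilde G_2$ are those for $\tilde A_{2n-1},\tilde D_{n+1},\tilde E_6,\tilde D_4$ respectively. Here $V$ is identified with the fixed space of the diagram automorphism. The direction is that of the sum of the positive roots exactly in types $\tilde A_n$ and $\tilde B_n$, including $\tilde C_2=\tilde B_2$.*

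*Proof.* Under this identification, $\alpha_i^\vee$ is the sum of an orbit of simple coroots of the simply laced system. The character of the twisted module $W_i$ is the restriction of the corresponding simply laced character [H]. Restriction preserves dimensions and multiplies all indices by one constant. Theorem 1 now gives the first claim.

The identification also matches the sums of the positive coroots. So it remains to test the simply laced types. Type A passes, and $E_6,E_7,E_8$ fail by the table. For $D_n$ with $n\ge4$, comparing the first two coefficients would require
$$\frac{4n(n-1)}{2n^2-n+1}=\frac{2n-3}{n-1},$$
which holds only for $n=3$. ∎

This proves and explains the coincidence between $\tilde C_n$ and $\tilde D_{n+1}$ observed in [AALP].

## 6. Proof of Theorem 4

### 6.1 The covariance matrix

In type A, $P_{\omega_k}$ is the elementary symmetric polynomial $e_k$. It does not depend on $q$, so $p_2(\omega_k)=0$. Theorem 3(a) then gives $\Sigma(\omega_k,\omega_l)=p_2(\omega_k+\omega_l)$.

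With $\omega_0=\omega_n=0$, the Pieri rule [M1, VI (6.24)] reads
$$e_ke_l=\sum_{j=0}^{\min(l,\,n-k)}P_{\omega_{k+j}+\omega_{l-j}}\prod_{i=1}^j\frac{(1-qt^{i-1})(1-t^{d+j+i})}{(1-t^i)(1-qt^{d+j+i-1})}.$$
For $j\ge1$ the product contains the factor $1-q$, and the rest telescopes at $q=1$. Hence
$$P_{\omega_k+\omega_l}=e_ke_l-\epsilon\sum_{j\ge1}\frac{1-t^{2j+d}}{(1-t^j)(1-t^{j+d})}\,e_{k+j}e_{l-j}+O(\epsilon^2).$$

The polynomial $e_ae_b$ has coefficient sum $\binom na\binom nb$. Its mean value of $|\nu|^2/r$ is
$$\frac{a(n-a)+b(n-b)}{n(n-1)}.$$
Passing from $(a,b)=(k,l)$ to $(k+j,l-j)$ lowers this mean by $2j(j+d)/(n(n-1))$. Differentiating $\sigma_{\omega_k+\omega_l}(e^{-\epsilon})$ at $\epsilon=0$ gives part (a). ∎

### 6.2 The generating function

The idea is that of quantum–classical duality between twisted spin chains and the Ruijsenaars–Schneider system [BLZZ]. We need the degenerate case in which all inhomogeneities coincide, and we prove it directly.

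**Solving (2).** The equations hold at $\phi=1$, $\gamma=0$. At this point, the derivative in $\phi$ of their left sides is the composite of two linear maps.

The first is $\dot\phi\mapsto\operatorname{diag}K_{\dot\phi}$. For $\dot\phi=1$, the first diagonal entry is nonzero. For $\dot\phi=x^m$ with $1\le m<n$, the first nonzero diagonal entry is $\pm\binom nm$, in position $n-m+1$. So this map is invertible.

The second is the Jacobian of the right sides of (2) with respect to $\gamma\in\mathbb R^n$. For $t>0$ it is invertible, because the right sides are $t^{-\binom k2}e_k(e^{\gamma_1},te^{\gamma_2},\dots,t^{n-1}e^{\gamma_n})$ and the numbers $1,t,\dots,t^{n-1}$ are distinct. For $t=0$ it is unitriangular.

The implicit function theorem gives a unique solution $\phi$, locally analytic in $(\gamma,t)$. For $\gamma\in V$, the equation with $k=n$ gives $\phi(1)=1$.

**Two modules.** Let $t>0$. The extended affine Hecke algebra $\mathcal H'$ of $GL_n$ is generated by $T_1,\dots,T_{n-1}$ and an invertible element $\pi$. Here $\pi T_i\pi^{-1}=T_{i+1}$ for $i\le n-2$, the element $\pi^n$ is central, and $T_0=\pi T_{n-1}\pi^{-1}$.

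Encode $w$ by the word $(j_1,\dots,j_n)$ with $j_i=w^{-1}(i)$. The action $T_i\mapsto M_i(\gamma)$ on $U$ extends to $\mathcal H'$ by
$$(\pi g)(j_1,\dots,j_n)=e^{\gamma_{j_1}}g(j_2,\dots,j_n,j_1).$$

The algebra $\mathcal H'$ also acts on power series in $x_1-1,\dots,x_n-1$, by
$$T_i=1+\frac{x_i-tx_{i+1}}{x_i-x_{i+1}}(s_i-1),\qquad (\pi F)(x)=\phi(x_1)F(x_2,\dots,x_n,x_1).$$
These operators commute with multiplication by symmetric series. They therefore act on the quotient $\mathcal C$ by the ideal generated by the symmetric series vanishing at $x=(1,\dots,1)$. This quotient is the coinvariant algebra, of dimension $n!$.

At the point $(1,\dots,1)$ we have
$$(T_i-1)F=(1-t)(\partial_{i+1}-\partial_i)F\qquad(1\le i<n),$$
$$(T_0-1)F=(1-t)\big(\partial_1-\partial_n-\phi'(1)\big)F.$$
Summing, evaluation at this point is a left eigenvector of $\sum_i(T_i-1)$ on $\mathcal C$, with eigenvalue $-(1-t)\phi'(1)$.

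**The modules are generically isomorphic.** Let $\mathsf e=\sum_{w\in W}S_w/\sum_{w\in W}t^{\ell(w)}$ be the symmetrizing idempotent. Both $\mathsf eU$ and $\mathsf e\,\mathcal C$ consist of the constants. By the Satake isomorphism, $\mathsf e\mathcal H'\mathsf e$ is generated by $\pi^{-n}\mathsf e$ and the elements $\mathsf e\pi^k\mathsf e$ for $1\le k\le n$. We compare the scalars by which the latter act. Write $\binom nk_t$ for the Gaussian binomial coefficient.

On $U$, the idempotent $\mathsf e$ averages with weights $t^{\ell(w)}$, and $\pi^k\mathbf 1=e^{\gamma_{j_1}+\dots+\gamma_{j_k}}$. So $\binom nk_t\,\mathsf e\pi^k\mathbf 1$ is the right side of (2).

On power series, $\pi^k1=\phi(x_1)\cdots\phi(x_k)$. The Hall–Littlewood symmetrization formula [M2, §5.5] gives
$$\binom nk_t\mathsf e\pi^k1=\sum_{|I|=k}\ \prod_{i\in I}\phi(x_i)\prod_{i\in I,\ j\notin I}\frac{tx_i-x_j}{x_i-x_j}.\tag{13}$$
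By multilinearity in the rows and the Vandermonde formula, $t^{\binom k2}$ times (13) is the coefficient of $z^k$ in
$$\frac{\det\big(x_i^{j-1}+z\phi(x_i)(tx_i)^{j-1}\big)}{\det\big(x_i^{j-1}\big)}=\det\big(1+zK\operatorname{diag}(1,t,\dots,t^{n-1})\big).$$
Here $K$ is the matrix of multiplication by $\phi$ modulo $\prod_i(x-x_i)$, in the monomial basis. Setting all $x_i=1$ turns $K$ into $K_\phi$. So in $\mathcal C$, the expression (13) is the left side of (2).

Equation (2) therefore says that $\mathsf eU\cong\mathsf e\,\mathcal C$ as $\mathsf e\mathcal H'\mathsf e$-modules.

The computation in Lemma 5 shows that $U$ is generated by the indicator function of the identity, on which $Y^\eta$ acts by $e^{(\gamma,\eta)}$. So $U$ is a principal series module, and it is irreducible for generic $\gamma$ [K]. A simple module not killed by an idempotent is determined by its image under that idempotent. Hence, for generic $\gamma$, $U$ is a composition factor of $\mathcal C$. Both have dimension $n!$, so $U\cong\mathcal C$.

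**Conclusion.** It follows that $-(1-t)\phi'(1)$ is an eigenvalue of $L_\gamma$ for generic small $\gamma$ and $t>0$. By continuity this holds for all small $\gamma$, and also for $t=0$. This eigenvalue tends to $0$ with $\gamma$. Since $0$ is a simple eigenvalue of $L_0$, it equals $\Lambda(\gamma)$. ∎
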